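\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand\R{\mathbb R}
\newcommand\HH{\mathbb H}
\newcommand\cH{\mathcal H}
\newcommand\cC{\mathcal C}
\newcommand\cR{\mathcal R}
\newcommand\bu{\mathbf u}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newtheorem{thm}{Theorem}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem*{nb}{Remark}

\title{\bf Stable pyramids in the blow-up surface of the semilinear wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the subconformal semilinear wave equation in $N$ space dimensions. We prove that, from dimension four on, pyramid-shaped singularities of the blow-up surface cannot be removed by perturbing the data. For every $k$ with $4\le k\le N$, we find an open set of initial data, with no symmetry, whose solutions all have a characteristic point carrying $k$ solitons. The tangent cone of the blow-up surface at that point is a pyramid with $k$ light-like faces. In particular, the one-dimensional theory does not describe generic blow-up when $N\ge4$.

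More generally, we attach an index $m$ to each pyramid. A non-degenerate centred pyramid is stable when $k+m\le N+1$. Under a restriction on the power which is void for $N\le3$, generic solutions have no pyramid with $k+m>N+1$. For the square pyramid of Merle and Zaag, the threshold is $N=4$.
\end{abstract}

\section{Introduction}

This paper deals with the equation
\begin{equation}\label{equ}
\partial_t^2u=\Delta u+f(u),\quad f(u)=|u|^{p-1}u,\qquad (u,\partial_tu)(0)=\bu\in H^1\times L^2(\R^N),
\end{equation}
where $N\ge2$ and $1<p<\frac{N+3}{N-1}$. A solution which is not global is defined on a set
\[
D=\{(t,x)\;|\;0\le t<T(x)\},
\]
where $T$ is 1-Lipschitz (see Alinhac \cite{A}). The graph $\Gamma$ of $T$ is the blow-up surface. A point $x_0$ is non-characteristic if $T(x)\ge T(x_0)-\delta|x-x_0|$ near $x_0$ for some $\delta<1$, and characteristic otherwise.

\medskip

For $N=1$, Merle and Zaag \cite{MZ07,MZ08,MZ12a,MZ12b} and C\^ote and Zaag \cite{CZ} gave a complete description. A non-characteristic point carries one soliton, and $T$ is $C^1$ near it. Characteristic points are isolated, and each of them carries $k\ge2$ solitons with alternating signs. Such a point must occur between two regions where $u$ blows up with opposite signs, so that characteristic points survive perturbations \cite{MZ12a}. See also Azaiez, Jendrej and Zaag \cite{AJZ} for complex-valued solutions.

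\medskip

For $N\ge2$, the blow-up rate was found in \cite{MZ03,MZ05}. Non-characteristic points with one soliton are stable, and $T$ is $C^1$ near them \cite{MZ16,MZ15}. In high regularity, Kadar and Li \cite{KL} proved that space-like blow-up surfaces are stable for every power. In all these stability results, the solution behaves at each point like a Lorentz transform of the solution of the ODE $u''=u^p$.

A singularity of a new kind was constructed by Merle and Zaag in \cite{MZ18} (see also the survey \cite{Z}). In dimension two, they found a point with four solitons, placed on a square with alternating signs, near which $\Gamma$ is close to a pyramid. Their data have the symmetries of the square, and one parameter is finely tuned.

\medskip

This raises the following question: \emph{is such a multi-dimensional singularity an accident of symmetry, or does it occur for an open set of data?} We show that the answer depends on the dimension, and we compute the threshold.

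\medskip

We need a Lorentz-invariant form of the similarity variables. Set
\[
\beta=\frac2{p-1},\qquad \alpha=\beta-\frac{N-1}2>0,\qquad \kappa_0=(\beta(\beta+1))^{\frac1{p-1}}.
\]
For $X=(t,x)$ and $X'=(t',x')$, let $\la X,X'\ra=tt'-x\cdot x'$. Let $\HH=\{z=(z_0,z')\;|\;\la z,z\ra=1,\ z_0>0\}$ be the hyperbolic space of dimension $N$. The open backward light cone $K(X_0)$ with vertex $X_0$ consists of the points $X_0-e^{-s}z$, with $s\in\R$ and $z\in\HH$. The function
\begin{equation}\label{defv}
v_{X_0}(s,z)=e^{-\beta s}u(X_0-e^{-s}z)
\end{equation}
solves the damped Klein--Gordon equation
\begin{equation}\label{eqv0}
\partial_s^2v+2\alpha\partial_sv+Hv=f(v),\qquad H=-\Delta_\HH-\tfrac{(N-1)^2}4+\alpha^2\ge\alpha^2 .
\end{equation}
We write $\vec v=(v,\partial_sv)$ and $\cH=H^1\times L^2(\HH)$. The solitons are the stationary solutions
\[
Q_a(z)=\kappa_0\la a,z\ra^{-\beta},\qquad a=(\cosh r,\ \omega\sinh r)\in\HH,\quad|\omega|=1 .
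\]
They are the solitons of \cite{MZ18}: we have $z_0^\beta Q_a(z)=\kappa(d,y)$ with $d=\omega\tanh r$ and $y=-z'/z_0$.

\begin{defi}[Balanced configurations]
A configuration $\cC=(\sigma_i,\omega_i,\mu_i)_{i\le k}$ consists of signs $\sigma_i=\pm1$, distinct unit vectors $\omega_i\in\R^N$ and weights $\mu_i>0$. Its interaction matrix is
\[
P_{ij}=-\sigma_i\sigma_j\,\mu_i\mu_j\,|\omega_i-\omega_j|^{-2\beta}\quad(i\ne j),\qquad P_{ii}=0 .
\]
It is \emph{balanced} if $\sum_jP_{ij}=1$ for all $i$. Its \emph{index} $m$ is the number of negative eigenvalues of $\mathrm{Id}+P$. It is \emph{non-degenerate} if $\mathrm{Id}+P$ is invertible, and \emph{centred} if $0$ belongs to the affine hull of the $\omega_i$.
\end{defi}

\begin{defi}[Pyramid points]\label{defpyr}
Let $\cC$ be balanced and $X_0=(T(x_0),x_0)$. We call $x_0$ a pyramid point with configuration $\cC$ if there are $a_i(s)=(\cosh r_i(s),\omega_i(s)\sinh r_i(s))$ such that, as $s\to\infty$,
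\begin{equation}\label{asympt}
\Big\|\vec v_{X_0}(s)-\Big(\sum_{i=1}^k\sigma_iQ_{a_i(s)},0\Big)\Big\|_\cH\to0,\qquad \omega_i(s)\to\omega_i,\qquad \sqrt{c_*s}\,e^{-\beta r_i(s)}\to\mu_i .
\end{equation}
The norm is taken on the part of the hyperboloid lying in $\{t>0\}$, and $c_*(N,p)>0$ is given by Corollary \ref{corslow}.
\end{defi}

Thus $r_i(s)\sim\frac{p-1}4\log s$, which is the rate found in \cite{MZ18}. The balance condition is forced by the dynamics, see \eqref{slow}.

Let $\mathcal E$ be the energy space $H^1\times L^2(\R^N)$ if $(N-2)p\le N+1$, which always holds when $N\le5$. Otherwise, let $\mathcal E=H^{3/2}\times H^{1/2}(\R^N)$. Our main result is the following.

\begin{thm}[Stable pyramids with up to $N$ faces]\label{th1}
Let $N\ge4$, let $k=k_++k_-\le N$ with $k_\pm\ge2$, and let $\epsilon>0$. There is a non-empty open subset of $\mathcal E$ such that every solution with data in this set blows up and has a point $x_0$ with the following properties:\\
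{\bf(A) (Decomposition into $k$ solitons).} $x_0$ is a pyramid point with $k_+$ positive and $k_-$ negative solitons. The directions $\omega_i$ are within $\epsilon$ of the vertices of a regular simplex inscribed in the unit sphere of $\R^{k-1}$.\\
{\bf(B) (The tangent cone is a pyramid).} The point $x_0$ is characteristic, and
\begin{equation}\label{cone}
T(x)=T(x_0)+\min_{1\le i\le k}\omega_i\cdot(x-x_0)+o(|x-x_0|)\quad\mbox{as }x\to x_0 .
\end{equation}
{\bf(C) (Size of the set of vertices).} The set of points satisfying (A) and (B) has positive $(N-k)$-dimensional Hausdorff outer measure.
\end{thm}

Theorem \ref{th1} follows from the first half of a general criterion.

\begin{thm}[The threshold dimension]\label{th2}\ \\
(i) {\bf(Stability).} Let $\bar\cC$ be balanced, non-degenerate and centred, with $k\ge3$ and $k+m\le N+1$. For every neighborhood of $\bar\cC$, there is a non-empty open subset of $\mathcal E$ whose solutions all have pyramid points satisfying \eqref{cone}, with configuration in that neighborhood. These points form a set of positive $(N+1-k-m)$-dimensional Hausdorff outer measure.\\
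(ii) {\bf(Instability).} Assume that
\begin{equation}\label{condp}
(N-2)p\le N,
\end{equation}
which always holds when $N\le3$. For all data in a residual subset of $H^1\times L^2$, every pyramid point satisfies $k+m\le N+1$.
\end{thm}

\begin{coro}[Dimension four is critical]\label{cor3}\ \\
(i) If $N\le3$, generic solutions have no pyramid point with $k\ge3$.\\
(ii) If $N\ge4$ and \eqref{condp} holds, pyramid points with $k\ge3$ solitons occur for an open set of data if and only if $4\le k\le N$.\\
(iii) Pyramid points close to the square with alternating signs occur for an open set of data if and only if $N\ge4$.
\end{coro}

\begin{nb}
The inequality $k+m\le N+1$ compares instabilities with translations. Each soliton has one exponentially growing mode, and the configuration has $m$ more modes which grow like powers of $s$. The vertex can move in $N+1$ directions. We arrange the data so that moving the vertex sweeps through all $k+m$ modes. A perturbation of the data then displaces the vertex without destroying it.
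\end{nb}

\begin{nb}
Theorem \ref{th2} (ii) concerns pyramid points only, and we do not classify all characteristic points. We also prove nothing about the edges of the pyramid, and we do not claim that the vertex is an isolated characteristic point. No statement of \cite{MZ18} is used in the proofs.
\end{nb}

\begin{nb}
Several tools come from earlier work. Hyperboloidal variables are classical (see Tataru \cite{T}), and the energy of \eqref{eqv0} is the Lorentz-invariant counterpart of the functional of Antonini and Merle \cite{AM}. Our modulation analysis follows that of C\^ote, Martel, Yuan and Zhao \cite{CMYZ} for the damped Klein--Gordon equation on $\R^N$. The shooting method is that of \cite{CZ,MZ18}, and the idea that solitons are lost when the vertex moves comes from \cite{MZ12b,MZ18}. On $\R^N$, C\^ote and Du \cite{CD} constructed symmetric multi-solitons of the damped equation, and Ishizuka \cite{I} showed that two positive and two negative solitons end up on a line or on a rhombus. On $\HH$, the directions of the solitons converge before they can rearrange, which is why simplices occur.
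\end{nb}

The rest of the paper has four sections:\\
- In Section \ref{sec2}, we construct the open set of data.\\
- In Section \ref{sec3}, we prove \eqref{cone} by measuring the energy dissipated at nearby vertices.\\
- In Section \ref{sec4}, we prove the instability below the threshold.\\
- In Section \ref{sec5}, we compute the index of the simplex and of the square, and conclude.\\
The modulation estimates are proved in two appendices.

\section{Construction of an open set of data with a $k$-soliton point}\label{sec2}

We first describe the dynamics near $k$ solitons, in the presence of a source term. Then we trap one solution in every suitable family with $k+m$ parameters. Finally, we realize such a family with a single solution of \eqref{equ}, seen from different vertices.

\subsection{The equation with a source term}

Hyperboloids reach the region $t<0$, so we extend $u$ to the past at the cost of a source. If $\partial_t^2\tilde u=\Delta\tilde u+f(\tilde u)+F$ in $K(X_0)$, then the transform \eqref{defv} of $\tilde u$ solves
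\begin{equation}\label{eqv}
\partial_s^2v+2\alpha\partial_sv+Hv=f(v)+g,\qquad g(s,z)=e^{-(\beta+2)s}F(X_0-e^{-s}z).
\end{equation}
We denote by $(\cdot|\cdot)$ and $\|\cdot\|$ the scalar product and the norm of $L^2(\HH)$. For pairs, we set $\|(q,\eta)\|^2=(Hq|q)+\|\eta\|^2$, which is an equivalent norm on $\cH$. Since $dX=e^{-(N+1)s}ds\,dz$, we have
\begin{equation}\label{gF}
\int e^{(2\alpha+2)s}\|g(s)\|^2ds=\int_{K(X_0)}F^2dX .
\end{equation}
The energy $E(\vec v)=\frac12\|\vec v\|^2-\frac1{p+1}\int_\HH|v|^{p+1}$ satisfies
\begin{equation}\label{energy}
\frac{d}{ds}E(\vec v)=-2\alpha\|\partial_sv\|^2+(g|\partial_sv).
\end{equation}

We use the standard subcritical Cauchy theory, which rests on local-in-time Strichartz estimates (see \cite{LS} on $\R^N$, \cite{K} for variable coefficients and \cite{AP} on $\HH$):

\smallskip\noindent
- For data in $\cH$ and $g\in L^2_{loc}(L^2)$, equation \eqref{eqv} has a unique maximal solution in the Strichartz class. It is continuous with values in $\cH$, satisfies \eqref{energy}, and can be continued as long as $\|\vec v\|$ is bounded. It depends continuously on the data and on $g$. Under \eqref{condp}, the map $f:H^1\to L^2$ is $C^1$, and so is this dependence.\\
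- Suppose that $F$ vanishes for $t>t_1$, and that $\tilde u$ has the same Cauchy data as $u$ on $K(X_0)\cap\{t=t_1\}$. Then $v$ is global if and only if $K(X_0)\cap\{t\ge t_1\}\subset D$, and in that case $\tilde u=u$ there.

\smallskip\noindent
The second fact follows from local uniqueness and from the energy estimates between two space-like hypersurfaces, since each hyperboloid meets $\{t\ge t_1\}$ in a compact set.

\subsection{Modulation and dynamics near $k$ solitons}

Since $\beta>\frac12$, we can fix exponents such that
\begin{equation}\label{theta}
1+\frac1{2\beta}<\theta<\theta_1<\min\Big(2,1+\frac1\beta\Big).
\end{equation}
Given signs $\sigma_i$ and $a=(a_1,\dots,a_k)\in\HH^k$, we set
\[
Q_i=Q_{a_i},\quad S=\sum_i\sigma_iQ_i,\quad G_{ij}=\la a_i,a_j\ra,\quad W=\max_{i\ne j}G_{ij}^{-\beta},\quad L_a=H-\sum_ipQ_i^{p-1}.
\]
Let $Y_i=\la a_i,z\ra^{-\beta-1}$. Let $Z_{il}$, $1\le l\le N$, be the derivatives of $Q_i$ with respect to $a_i$ along an orthonormal frame. We use frames with bounded covariant derivatives, for instance the polar frame when $r_i\ge1$. All these functions, and their derivatives with respect to $a_i$ or $z$, are bounded by $CQ_i$. For $\vec q=(q,\eta)$, we define
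\[
b_i(a,\vec q)=(\eta+(1+2\alpha)q\,|\,Y_i),\qquad n_{il}(a,\vec q)=(\eta+2\alpha q\,|\,Z_{il}).
\]
We also define the function $I$ by $I(\la a,a'\ra)=\int_\HH Q_a^pQ_{a'}$.

Suppose that $\vec v$ is close to a sum of solitons for which $W$ is small. By the implicit function theorem, there is a unique nearby $a$ such that
\begin{equation}\label{mod}
\vec v=(S,0)+\vec q,\qquad n_{il}(a,\vec q)=0\ \mbox{ for all }i,l .
\end{equation}
Indeed, the Jacobian matrix is a small perturbation of a fixed invertible diagonal matrix. The parameter $a$ is a $C^1$ function of $\vec v$, and $\|\vec q\|$ is at most a constant times the distance to the initial sum. We write $b=(b_i(a,\vec q))_i$.

\begin{lem}[Dynamics of the parameters]\label{lemdyn}
Let $v$ solve \eqref{eqv}. As long as $W+\|\vec q\|$ is small, we have, for $s\ge s_1$,
\begin{align}
\dot a_i&=c_1\sum_{j\ne i}\sigma_i\sigma_j\nabla_{a_i}I(G_{ij})+\cR_i(a,\vec q,g),\label{eqa}\\
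|\dot b-b|&\le C(W+\|\vec q\|^2+\|g\|),\label{eqb}\\
\|\vec q(s)\|^2&\le Ce^{-c(s-s_1)}\|\vec q(s_1)\|^2+C|b(s)|^2+C\int_{s_1}^se^{-c(s-s')}\big(|b|^2+W^{\theta_1}+\|g\|^2\big)ds',\label{eqq}
\end{align}
where $c_1,c>0$. The remainder is affine in $g$, with bounded linear part, and
\begin{equation}\label{estR}
|\cR|+|\nabla_a\cR|\le C(W^{\theta_1}+\|\vec q\|^2+\|g\|),\qquad \|\nabla_{\vec q}\cR\|\le C(W^{\theta_1/2}+\|\vec q\|+\|g\|).
\end{equation}
\end{lem}
\begin{proof} See Appendix \ref{appA}.\end{proof}

Now fix a balanced configuration $\bar\cC$ with matrix $\bar P$. Write $a_i=(\cosh r_i,\omega_i\sinh r_i)$ and $\mu_i=\sqrt{c_*s}\,e^{-\beta r_i}$, and let $P$ be the matrix of $(\sigma_i,\omega_i,\mu_i)$. Let $\xi$ be the coordinates of $(\log(\mu_i/\bar\mu_i))_i$ in an orthonormal eigenbasis of $-\frac12(\mathrm{Id}+\bar P)$, with eigenvalues $\gamma_j$. We split $\xi=(\xi^+,\xi^-)$, where $\xi^+\in\R^m$ corresponds to the eigenvalues $\gamma_j>0$.

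\begin{cor}[The slow system]\label{corslow}
There is $c_*(N,p)>0$ such that the following holds when $|\xi|+|\omega-\bar\omega|$ is small and $s$ is large. The quantities $sW$ and $s^{-\frac1{2\beta}}\sinh r_i$ are bounded above and below, and
\begin{equation}\label{slow}
s\frac{\dot\mu_i}{\mu_i}=\frac12\Big(1-\sum_jP_{ij}\Big)+\Phi_i-\beta s\cR_i^r,\qquad s\dot\omega_i=\Psi_i+\frac{s}{\sinh r_i}\cR_i^\omega .
\end{equation}
Here $\cR_i^r$ and $\cR_i^\omega$ are the radial and angular parts of $\cR_i$. The functions $\Phi$ and $\Psi$ of $(s,\xi,\omega)$ are $O(s^{-1/\beta})$, together with their derivatives in $(\xi,\omega)$. In particular,
\begin{equation}\label{eqxi}
s\dot\xi_j=\gamma_j\xi_j+O\big(|\xi|^2+|\omega-\bar\omega|+s^{-1/\beta}+s|\cR|\big).
\end{equation}
\end{cor}
\begin{proof}
We have
\[
G_{ij}=\cosh(r_i-r_j)+\tfrac12\sinh r_i\sinh r_j|\omega_i-\omega_j|^2=\tfrac18e^{r_i+r_j}|\omega_i-\omega_j|^2\big(1+O(s^{-1/\beta})\big),
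\]
and this expansion can be differentiated. By \eqref{Iprime}, the radial part of \eqref{eqa} reads
\[
\dot r_i=-\frac{c_*}{2\beta}\sum_{j\ne i}\sigma_i\sigma_j|\omega_i-\omega_j|^{-2\beta}e^{-\beta(r_i+r_j)}\big(1+O(s^{-1/\beta})\big)+\cR_i^r,
\]
which defines $c_*$. The sum in \eqref{eqa} contributes $O(W/\sinh^2r_i)$ to $\dot\omega_i$. This gives \eqref{slow}. Since the rows of $\bar P$ add up to $1$, the derivative of $(\sum_jP_{ij})_i$ with respect to $\log\mu$ at $\bar\cC$ is $\mathrm{Id}+\bar P$. This gives \eqref{eqxi}.
\end{proof}

\subsection{A topological argument}

We now assume that $\bar\cC$ is non-degenerate. Let $\epsilon>0$ be small and let $s_0$ be large. For $\lambda=(\lambda',\lambda'')\in\Lambda=[-\frac52,\frac52]^{k+m}$, let $a^\lambda\in\HH^k$ be the point whose coordinates at time $s_0$ are $\omega=\bar\omega$, $\xi^+=\epsilon\lambda''$ and $\xi^-=0$. Let
\[
\nu_i^\lambda=-\sigma_i\lambda_i'\,s_0^{-\theta/2}/c_2,\qquad c_2=(2+2\alpha)\beta\kappa_0\|Y_i\|^2 .
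\]
We take as initial data for \eqref{eqv} the Cauchy data at $s=s_0$ of
\begin{equation}\label{init}
\sum_i\sigma_i\kappa_0\big(\la a_i^\lambda,z\ra+\nu_i^\lambda e^{s-s_0}\big)^{-\beta}.
\end{equation}
Sources are measured with the norm
\[
[g]=\int_{s_0}^\infty s^{\theta/2}\|g\|\,ds+\Big(\int_{s_0}^\infty s^\theta\|g\|^2ds\Big)^{1/2}.
\]

\begin{prop}[A trapped solution in every family]\label{proptrap}
Let $\epsilon$ be small enough, and then $s_0$ large enough. Let $\lambda\mapsto g^\lambda$ be continuous from $\Lambda$ to $L^2_{loc}(L^2)$, with $[g^\lambda]\le\epsilon^2$. Then there is $\lambda\in\Lambda$ such that the solution of \eqref{eqv} with source $g^\lambda$ and data \eqref{init} is global and satisfies \eqref{asympt}, for a balanced configuration within $C\epsilon$ of $\bar\cC$.
\end{prop}

\begin{proof}
In this proof, $o(1)$ refers to $s_0\to\infty$. Set $y=(s^{\theta/2}b,\ \xi^+/\epsilon)\in\R^{k+m}$.

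\medskip
{\bf Step 1: Initialization.} At time $s_0$, the data differ from $(\sum\sigma_iQ_{a_i^\lambda},0)$ by
\[
-\beta\kappa_0\sum_i\sigma_i\nu_i(Y_i,Y_i)+O(|\nu|^2).
\]
We have $(Y_i|Z_{il})=0$, and scalar products between different solitons are $o(1)$. Hence modulation moves $a$ by $o(|\nu|)$, and
\[
y(s_0)=\lambda+o(1),\qquad\|\vec q(s_0)\|\le Cs_0^{-\theta/2}.
\]
Given a large $C_1$, let $[s_0,s^*(\lambda))$ be the maximal interval on which the solution exists, is decomposed as in \eqref{mod}, and satisfies
\begin{equation}\label{boot}
|y|_\infty<3,\qquad \|\vec q\|<C_1s^{-\theta/2},\qquad|\xi^-|<\epsilon,\qquad|\omega-\bar\omega|<\epsilon^2 .
\end{equation}

{\bf Step 2: Reduction to finite dimension.} On that interval, \eqref{eqq} gives $\|\vec q\|\le Cs^{-\theta/2}$, with $C$ independent of $C_1$. We fix $C_1=2C$. Then $|\cR|\le C(s^{-\theta}+\|g\|)$, and \eqref{slow} yields
\begin{equation}\label{omega}
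\int_{s_0}^{s^*}|\dot\omega|\,ds=o(1).
\end{equation}
Equation \eqref{eqxi} becomes $s\dot\xi_j=\gamma_j\xi_j+O(\epsilon^2+s\|g\|)$. For $\gamma_j<0$, it follows that $|\xi_j|\le C\epsilon^2$. The last three bounds in \eqref{boot} are thus strictly improved. Therefore $s^*<\infty$ can only occur if $|y|_\infty$ reaches $3$.

\medskip
{\bf Step 3: No return.} By \eqref{eqb}, the first $k$ components of $y$ satisfy
\[
\dot y_j=\Big(1+\frac\theta{2s}\Big)y_j+o(1)+O(s^{\theta/2}\|g\|).
\]
The other components satisfy $s\dot y_j=\gamma y_j+O(\epsilon+s\|g\|/\epsilon)$, with some $\gamma>0$. Hence
\[
\pm\dot y_j\ge-Cs^{\theta/2}\|g\|/\epsilon\quad\mbox{whenever }\pm y_j\ge1 .
\]
The integral of the right-hand side is $O(\epsilon)$. So, once $\pm y_j>2$, we have $\pm y_j>1$ until the time $s^*$.

\medskip
{\bf Step 4: Conclusion.} Let $\Lambda_j^\pm$ be the set of $\lambda$ such that $\pm y_j(s)>2$ for some $s\in[s_0,s^*(\lambda))$. These sets are open in $\Lambda$, by continuous dependence. By Step 3, $\Lambda_j^+$ and $\Lambda_j^-$ are disjoint. By Step 1, they contain the faces $\{\lambda_j=\pm\frac52\}$. Apply the Poincar\'e--Miranda theorem to the functions
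\[
\lambda\mapsto\mathrm{dist}(\lambda,\Lambda\setminus\Lambda_j^+)-\mathrm{dist}(\lambda,\Lambda\setminus\Lambda_j^-).
\]
We get a point $\lambda$ which lies in none of the sets $\Lambda_j^\pm$. For this point, $|y|_\infty\le2$ on $[s_0,s^*)$, hence $s^*=\infty$.

By \eqref{omega}, $\omega(s)$ has a limit $\omega^\infty$. Since $\bar\cC$ is non-degenerate, the implicit function theorem gives balanced weights $\mu^\infty$ for $\omega^\infty$, close to $\bar\mu$. The function $\zeta=(\log(\mu_i/\mu_i^\infty))_i$ is bounded and solves
\[
s\dot\zeta=-\tfrac12(\mathrm{Id}+\bar P)\zeta+O(\epsilon|\zeta|)+O(s\|g\|)+e(s),\qquad e(s)\to0 .
\]
Integrating the stable components forward and the unstable ones backward from infinity, we get $\limsup|\zeta|\le C\epsilon\limsup|\zeta|$. Thus $\zeta\to0$, and \eqref{asympt} holds.
\end{proof}

\subsection{Derivation of an open set of data for equation \eqref{equ}}\label{secdata}

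\begin{prop}[One solution contains the whole family]\label{propdata}
Let $\bar\cC$ be as in Theorem \ref{th2} (i), and write $x=(x',x'',x''')$, where $x'''$ has $N+1-k-m$ components. For every small $\epsilon>0$, there is an open ball of $\mathcal E$ with the following property. For all data in this ball and all $|x_0'''|\le1$, there is a pyramid point $x_0=(x_0',x_0'',x_0''')$ whose configuration is within $C\epsilon$ of $\bar\cC$.
\end{prop}

\begin{proof}
By Lemma \ref{lemindex} below, $N\ge4$, so that $\beta>1$. In this proof we use $e^{s_0-s}$ instead of $e^{-s}$ in \eqref{defv}, which only shifts the time $s$. Then \eqref{init} is the transform, with vertex $0$, of
\[
U^\lambda(X)=\sum_i\sigma_i\kappa_0\big(\nu_i^\lambda-\la a_i^\lambda,X\ra\big)^{-\beta}.
\]
Each term of this sum solves \eqref{equ}. On $\overline{K(0)}\cap\{t\le-\frac14\}$, we have
\begin{equation}\label{positive}
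-\la a_i^\lambda,X\ra\ge e^{-r_i}|t|\ge c\,s_0^{-\frac1{2\beta}}\gg|\nu_i^\lambda| .
\end{equation}

{\bf Step 1: Some of the parameters are translations.} After a rotation, the $\bar\omega_i$ span the space $\R^n$ of the first $n$ coordinates, which we call $x'$. Since $\bar\cC$ is centred, the vectors $(1,\bar\omega_i)$ span $\R^{1+n}$. We may assume that the first $n+1$ of them form a basis. For large $s_0$, there is then a unique $\Theta^\lambda\in\R^{1+n}$ such that $\la a_i^\lambda,\Theta^\lambda\ra=\nu_i^\lambda$ for $i\le n+1$. It depends continuously on $\lambda$, and it tends to $0$ as $s_0\to\infty$. We can write
\[
U^\lambda(X+\Theta^\lambda)=V(\pi^\lambda;t,x'),\qquad \pi^\lambda=\Big(\lambda'',\ \big(\nu_i^\lambda-\la a_i^\lambda,\Theta^\lambda\ra\big)_{i>n+1}\Big)\in\R^{k+m-n-1}.
\]
Here $V(\pi;\cdot)$ is the function defined like $U^\lambda$, with $\nu_1=\dots=\nu_{n+1}=0$ and with the other parameters given by $\pi$. Since $k+m-1\le N$, we can take for $x''$ the next $k+m-n-1$ coordinates.

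\medskip
{\bf Step 2: The other parameters become positions.} Fix $s_0$, and let $\delta>0$ be small. Define the vertices
\[
X^\lambda=\big((\tfrac12,0)-\Theta^\lambda,\ \pi^\lambda/\delta,\ x_0'''\big),\qquad\mbox{so that}\qquad U^\lambda(X-X^\lambda)=V(\pi^\lambda;t-\tfrac12,x').
\]
Let $B^\lambda$ be the closed ball $\overline{K(X^\lambda)}\cap\{t=0\}$. The set of all $(x',\pi^\lambda,0)$ with $\lambda\in\Lambda$ and $x\in B^\lambda$ is compact and does not depend on $\delta$. By \eqref{positive}, the map $(x',\pi,x''')\mapsto(V,\partial_tV)(\pi;-\frac12,x')$ is smooth near this set. Let $\mathbf V\in C_c^\infty(\R^N)^2$ agree with it near this set, and define
\[
\bu^\delta(x)=\mathbf V(x',\delta x'',\delta x''').
\]
Let $\bu$ satisfy $\|\bu-\bu^\delta\|_{\mathcal E}<\delta$. On a neighborhood of $B^\lambda$ of fixed width, $\bu$ differs from the Cauchy data of $U^\lambda(\cdot-X^\lambda)$ by $O(\delta)$ in $\mathcal E$. This is uniform in $\lambda$ and $x_0'''$.

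\medskip
{\bf Step 3: The source.} Multiply this difference by a cut-off function which equals $1$ near $B^\lambda$ and depends continuously on $\lambda$. Solve the free wave equation with these data. Multiply the result by a cut-off function in time, equal to $1$ near $t=0$ and to $0$ for $t\le-\frac14$. We obtain a function $h^\lambda$.

Strichartz' estimate bounds $h^\lambda$ in $L^{2(N+1)/(N-2)}$ for data in $H^1\times L^2$, and in $L^{2(N+1)/(N-3)}$ for data in $H^{3/2}\times H^{1/2}$. By the definition of $\mathcal E$, the exponent is at least $2p$ in both cases. Thus $h^\lambda$ is $O(\delta)$ in $L^2\cap L^{2p}$, and $(\partial_t^2-\Delta)h^\lambda$ is $O(\delta)$ in $L^2$. Set
\begin{equation}\label{ext}
\tilde u=U^\lambda(\cdot-X^\lambda)+h^\lambda\quad\mbox{for }t\le0,\qquad F=1_{\{t<0\}}\big(\partial_t^2\tilde u-\Delta\tilde u-f(\tilde u)\big).
\end{equation}
The hyperboloid $s=s_0$ with vertex $X^\lambda$ lies in $\{t<-\frac14\}$, so the data there are exactly \eqref{init}. The source $g^\lambda$ is continuous in $\lambda$. We split it as $g_1+g_2$, where $g_1$ is its value when $h^\lambda=0$. By \eqref{gF}, we have $[g_2]\le C(s_0)\delta$.

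By \eqref{positive}, each term of \eqref{init} is comparable to $Q_{a_i^\lambda}$ in the region $\{t<0\}$. Hence \eqref{AB} and \eqref{pt1} give $\|g_1\|^2\le Cs_0^{-\theta_1}$. Moreover, $z_0\ge e^{s-s_0}/4$ on the support of $g_1$, and $|g_1|\le C\max_i(e^{r_i}/z_0)^{p\beta}$. Since $2p\beta=N-1+2\alpha+4$, we get
\[
\|g_1(s)\|^2\le C\min\big(s_0^{-\theta_1},\ s_0^p\,e^{-4(s-s_0)}\big),\qquad\mbox{hence}\qquad[g_1]\le Cs_0^{(\theta-\theta_1)/2}\log s_0 .
\]
Taking $s_0$ large, and then $\delta$ small, we obtain $[g^\lambda]\le\epsilon^2$.

Proposition \ref{proptrap} now gives $\lambda$ such that $K(X^\lambda)\cap\{t\ge0\}\subset D$ and \eqref{asympt} holds at $X_0=X^\lambda$. The integral of $|u|^{p+1}$ over the region corresponding to $\{s\le s'\le s+1,\ \mathrm{dist}(z,a_1(s'))\le1\}$ is at least $ce^{2\alpha s}$. These regions shrink to $X_0$. Therefore $X_0\notin D$, and $X_0\in\Gamma$.
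\end{proof}

\section{The shape of the blow-up surface near the vertex}\label{sec3}

\begin{prop}[The tangent cone]\label{propcone}
The points given by Proposition \ref{propdata} satisfy \eqref{cone}.
\end{prop}

Let $X_0$ be such a point of $\Gamma$. The extension \eqref{ext} can be used with every vertex $X_1$ close to $X_0$, since moving the vertex only changes the $\nu_i$ in \eqref{init} and translates $F$. We get a solution $v_{X_1}$ of \eqref{eqv} whose data and source depend continuously on $X_1$. The source decays exponentially in $L^2$, uniformly in $X_1$.

We proceed in two steps. First, we show that a blow-up point retains a definite amount of energy. Then we show that a vertex inside the pyramid would dissipate all the energy, while a vertex outside would dissipate an infinite amount.

\medskip
{\bf Step 1: An energy gap.}

\begin{lem}[A lower bound on the energy at blow-up points]\label{lemgap}
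There is $c_3>0$ such that $\lim_{s\to\infty}E(\vec v_{X_1}(s))\ge c_3$ for all $X_1\in\Gamma$ close to $X_0$.
\end{lem}
\begin{proof}
The solution $v=v_{X_1}$ is global. By \eqref{energy}, the limit exists in $[-\infty,\infty)$. Suppose that it is less than $c_3$. We claim that $\liminf\|\vec v\|^2\le C_2c_3$, where $C_2$ depends only on $N$ and $p$.

If not, we use the concavity method of Levine \cite{L}. For a large $s_1$, set
\[
\mathcal I=\|v\|^2+2\alpha\int_{s_1}^s\|v\|^2,\qquad\mathcal J=\|\partial_sv\|^2+2\alpha\int_{s_1}^s\|\partial_sv\|^2 .
\]
The Cauchy--Schwarz inequality gives $(\mathcal I'-2\alpha\|v(s_1)\|^2)^2\le4\mathcal I\mathcal J$. The equation gives
\[
\tfrac12\mathcal I''=\tfrac{p+3}2\|\partial_sv\|^2+\tfrac{p-1}2(Hv|v)-(p+1)E+(g|v).
\]
We insert \eqref{energy}, integrated from $s_1$, and use $p+1>\frac{p+3}2>2$. For some $c>0$, we get
\[
\mathcal I''+C\|g\|^2\ge(4+c)\mathcal J+c\|\vec v\|^2-Cc_3\ge(4+c)\mathcal J+c_3,
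\]
provided that $C_2$ is large. Let $\tilde{\mathcal I}=\mathcal I+C\int_{s_1}^s\int_{s_1}^{s'}\|g\|^2$. Then $\tilde{\mathcal I}'\to\infty$, and $\tilde{\mathcal I}'-\mathcal I'$ is bounded. Hence $\tilde{\mathcal I}\tilde{\mathcal I}''\ge(1+c')\tilde{\mathcal I}'^2$ for large $s$, with $c'>0$. The function $\tilde{\mathcal I}^{-c'}$ is then positive, decreasing and concave on a half-line, which is impossible. This proves the claim.

So, if $c_3$ is small, there is a time $s_2$ at which both $\|\vec v(s_2)\|$ and $\int_{s_2}^\infty\|g\|^2$ are small. By continuity, the same is true for all vertices $X_2$ close to $X_1$. Since $E\ge\frac14\|\vec v\|^2$ near $0$, identity \eqref{energy} shows that $v_{X_2}$ stays small and is global. Taking $X_2$ just above $X_1$, we get $X_1\in D$, a contradiction.
\end{proof}

Let $E_0=E(Q_a,0)>0$. By \eqref{asympt}, $E(\vec v_{X_0}(s))\to kE_0$. We combine \eqref{energy}, Lemma \ref{lemgap} and the continuity of $X_1\mapsto\vec v_{X_1}(s_1)$. If $s_1$ is large, we find that all $X_1\in\Gamma$ close enough to $X_0$ satisfy
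\begin{equation}\label{diss}
2\alpha\int_{s_1}^\infty\|\partial_sv_{X_1}\|^2ds\le kE_0-\frac{c_3}2 .
\end{equation}
In the original variables, the measure $2\alpha|\partial_sv_{X_1}|^2dz\,ds$ is
\begin{equation}\label{dens}
2\alpha\,\la X-X_1,X-X_1\ra^{\alpha-1}\big(\beta u+(X-X_1)^\mu\partial_\mu u\big)^2dX .
\end{equation}
It is invariant under Lorentz transforms and under the scaling of \eqref{equ}.

\medskip
{\bf Step 2: Proof of Proposition \ref{propcone}.}
We translate $X_0$ to the origin. Let $X_n\in\Gamma\setminus\{0\}$ tend to $0$, with $X_n/|X_n|\to(\hat t,\hat x)$, and set $\ell_i=\omega_i\cdot\hat x-\hat t$. It is enough to prove that $\min_i\ell_i=0$.

Fix $i$ with $\ell_i\ne0$, and choose $s_n\to\infty$ such that $e^{s_n}|X_n|\cosh r_i(s_n)=1$. Let $\mathcal L_n$ be a Lorentz transform sending $a_i(s_n)$ to $(1,0)$. By \eqref{eqa}, $a_i$ moves by $o(1)$ on time intervals of bounded length. Hence \eqref{asympt} gives
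\[
e^{-\beta s_n}u(e^{-s_n}\mathcal L_n^{-1}X)\to\sigma_iU_0(X)\ \mbox{ in }H^1_{loc}(K(0)),\qquad U_0=\kappa_0(-t)^{-\beta}.
\]
In these coordinates, the vertex $X_n$ becomes $\Xi_n=e^{s_n}\mathcal L_nX_n$. Its time component is $e^{s_n}\la a_i(s_n),X_n\ra$, which tends to $-\ell_i$. Moreover, $|\la\Xi_n,\Xi_n\ra|\le\cosh^{-2}r_i(s_n)\to0$. Along a subsequence, $\Xi_n$ therefore converges to a light-like vector $\Xi$ with time component $-\ell_i$.

On compact subsets of $K(0)\cap K(\Xi)$, the measure \eqref{dens} with vertex $X_n$ converges to
\[
2\alpha\,\la X-\Xi,X-\Xi\ra^{\alpha-1}\,\ell_i^2\,(\partial_tU_0)^2dX .
\]
For large $n$, these compact sets correspond to times $s\ge s_1$ in \eqref{diss}. There are two cases.

\smallskip
{\bf Case 1: $\ell_i<0$.} Then $K(0)\subset K(\Xi)$. In the region $|x|\le-t/2$ near $0$, the quantity $\la X-\Xi,X-\Xi\ra$ is comparable to $|t|$. The mass of the limit measure is at least $c\int_0^1\tau^{-\alpha-2}d\tau=\infty$. This contradicts \eqref{diss}, so this case does not occur.

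\smallskip
{\bf Case 2: $\ell_i>0$.} Then $K(\Xi)\subset K(0)$. The transform of $U_0$ with vertex $\Xi$ is $\kappa_0(z_0+\ell_ie^s)^{-\beta}$. This solution of \eqref{eqv0} tends in $\cH$ to a soliton as $s\to-\infty$, and to $0$ as $s\to\infty$. By \eqref{energy}, the limit measure has mass $E_0$.

\smallskip
Suppose finally that $\ell_i>0$ for all $i$. The compact sets attached to different indices are disjoint for large $n$, because the $\omega_i$ are distinct and $r_i\to\infty$. The lower limit of the left-hand side of \eqref{diss} is then at least $kE_0$, a contradiction. Thus $\min_i\ell_i=0$. \qed

\section{Instability below the threshold dimension}\label{sec4}

In this section, we assume \eqref{condp} and prove Theorem \ref{th2} (ii). We first show that trapped solutions satisfy $k+m$ Lipschitz constraints. Then we show that $N+1$ translations cannot meet these constraints.

\subsection{A cone condition for trapped solutions}

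Fix a balanced configuration $\bar\cC$, possibly degenerate, and a small $\epsilon=\epsilon(\bar\cC)$. We say that a global solution of \eqref{eqv} is \emph{trapped from $s_0$} if $[g]\le1/s_0$ and if, for all $s\ge s_0$, it is decomposed as in \eqref{mod} with
\[
\|\vec q\|\le s^{-\theta/2},\qquad|\xi|+|\omega-\bar\omega|\le\epsilon .
\]
Set $\varrho(s)=s^{\frac\theta2-\frac1{2\beta}}$. The symbol $\delta$ denotes the difference between quantities attached to two solutions, and $o(1)$ refers to $s_0\to\infty$. The following statement is a cone condition, as in invariant manifold theory \cite{BJ}.

\begin{lem}[Cone condition]\label{lemcone}
Two solutions $v$ and $\tilde v$ trapped from $s_0$ satisfy, at time $s_0$,
\begin{equation}\label{conecond}
|\delta\xi^+|+\varrho\,|b(a,\delta\vec q)|\le o(1)\,\varrho\,\|\delta\vec q\|+C\big(|\delta\xi^-|+|\delta\omega|+[\delta g]\big).
\end{equation}
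\end{lem}

\begin{proof}
Take $\kappa>0$ such that every positive $\gamma_j$ is at least $2\kappa$, and let $w=(s/s_0)^\kappa$. The quantities
\[
M_\xi=\sup_{s\ge s_0}\frac{|\delta\xi|}w,\qquad M_\omega=\sup_{s\ge s_0}\frac{|\delta\omega|}w,\qquad M_q=\sup_{s\ge s_0}\frac{\varrho\|\delta\vec q\|}w
\]
are finite. Let $M$ be their sum, and let $\hat g=\|g\|+\|\tilde g\|$. We also set
\[
d=\min\big(1,\max_i\mathrm{dist}(a_i,\tilde a_i)\big)\le Cw\,s^{\frac1{2\beta}}(M_\xi+M_\omega).
\]
To estimate a difference, we integrate the bound on the derivative along geodesics when $d<1$. When $d=1$, we bound the two terms separately.

\medskip
{\bf Step 1: The slow variables.} By \eqref{estR},
\[
|\delta\cR|+|\cR|d\le C\big((s^{-\theta}+\hat g)d+(s^{-\theta/2}+\hat g)\|\delta\vec q\|+\|\delta g\|\big)\le C\big(w\,e(s)M+\|\delta g\|\big),
\]
where $e(s)=s^{\frac1{2\beta}}(s^{-\theta}+\hat g)$. By \eqref{theta}, we have $\int_{s_0}^\infty e=o(1)$. Subtracting the equations \eqref{slow}, we get
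\begin{align*}
|\delta\dot\omega|&\le Cs^{-1-1/\beta}wM+C\big(w\,e(s)M+\|\delta g\|\big),\\
\Big|\delta\dot\xi_j-\frac{\gamma_j}s\delta\xi_j\Big|&\le\frac Cs\big(\epsilon|\delta\xi|+|\delta\omega|\big)+C\big(w\,e(s)M+\|\delta g\|\big).
\end{align*}
We integrate $\delta\omega$ and $\delta\xi^-$ forward from $s_0$. We integrate $\delta\xi^+$, which is bounded, backward from infinity. Since $\epsilon$ is small, we obtain
\begin{equation}\label{Mslow}
M_\xi+M_\omega\le C\big(|\delta\xi^-(s_0)|+|\delta\omega(s_0)|+[\delta g]\big)+o(1)M_q .
\end{equation}

{\bf Step 2: The fast variables.} With $\mathcal N$ as in Lemma \ref{lempt}, we have $\dot q=\eta-\dot S$ and $\dot\eta=-2\alpha\eta-L_aq+\mathcal N+g$. Hence
\[
\delta\dot q=\delta\eta+h_1,\qquad\delta\dot\eta=-2\alpha\,\delta\eta-L_a\delta q+h_2,
\]
where $h_1=-\delta\dot S$ and $h_2=\delta\mathcal N+\delta g-(L_a-L_{\tilde a})\tilde q$. By \eqref{eqa}, \eqref{estR} and \eqref{estN},
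\[
\|(h_1,h_2)\|\le C\Sigma,\qquad\Sigma=(s^{-\theta/2}+\hat g)d+(o(1)+\hat g)\|\delta\vec q\|+\|\delta g\| .
\]
The vector $b^*=b(a,\delta\vec q)$ is bounded and satisfies $\dot b^*=b^*+O(\Sigma)$. Therefore
\[
|b^*(s)|\le C\int_s^\infty e^{s-s'}\Sigma\,ds' .
\]
The orthogonality conditions give $|n(a,\delta\vec q)|\le Cs^{-\theta/2}d$. We now differentiate the quadratic form $\mathcal A(\delta\vec q)$ of \eqref{AB2} and use \eqref{coer2}. This gives
\[
\|\delta\vec q(s)\|^2\le Ce^{-c(s-s_0)}\|\delta\vec q(s_0)\|^2+C\big(|b^*|^2+s^{-\theta}d^2\big)(s)+C\int_{s_0}^se^{-c(s-s')}\big(|b^*|^2+\Sigma^2\big)ds' .
\]
Since $\varrho s^{-\theta/2}d\le Cw(M_\xi+M_\omega)$, these two bounds yield
\begin{align*}
\varrho(s_0)|b^*(s_0)|&\le C(M_\xi+M_\omega+[\delta g])+o(1)M_q,\\
M_q&\le C\big(\varrho(s_0)\|\delta\vec q(s_0)\|+M_\xi+M_\omega+[\delta g]\big).
\end{align*}
Together with \eqref{Mslow} and $|\delta\xi^+(s_0)|\le M_\xi$, this proves \eqref{conecond}.
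\end{proof}

\subsection{A category argument}

\begin{proof}[Proof of Theorem \ref{th2} (ii)]\ \\
{\bf Step 1: Pyramid points are trapped.} Let $X_0$ correspond to a pyramid point. Take a rational $t_1>0$ such that $u$ exists on $[0,t_1]\times\R^N$ and $X_0$ lies in $\{t\ge2t_1\}$. Let $\chi(t)$ be smooth, equal to $0$ for $t\le0$ and to $1$ for $t\ge t_1$, with $0\le\chi\le1$. We use the extension $\tilde u=\chi u$, whose source is
\[
F=2\chi'\partial_tu+\chi''u+(\chi-\chi^p)f(u).
\]
By \eqref{condp}, the map $\bu\mapsto F\in L^2$ is $C^1$. For smooth compactly supported data, $u$ is bounded in $H^2$ on $[0,t_1]$, so that $F\in H^1$.

The derivatives of $\chi$ are bounded in the variables $(s,z)$, and the solitons have vanishing norm in $\{t\le t_1\}$ as $s\to\infty$. Hence \eqref{asympt} holds for $\tilde u$ on all of $\HH$. Let $\phi(s)=\sup_{s'\ge s}\|\vec q(s')\|$, which tends to $0$. Integrating \eqref{eqb} from infinity, we get $|b(s)|\le C(s^{-1}+\phi(s)^2)$. Then \eqref{eqq}, with $s_1=s/2$, gives
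\[
\phi(s)\le Cs^{-\theta_1/2}+\big(Ce^{-cs/4}+C\phi(s/2)\big)\phi(s/2),
\]
and so $\phi(s)=O(s^{-\theta_1/2})$. Thus $v$ is trapped from every large $s_0$, near any balanced $\bar\cC$ whose open $\epsilon(\bar\cC)$-neighborhood contains the limiting configuration.

Countably many of these neighborhoods cover the balanced configurations with $k+m>N+1$. We may therefore fix such a $\bar\cC$, a rational $t_1$ and a large integer $s_0$. Let $\mathcal Z$ be the set of pairs $(\bu,X_0)$, with $t_1$ admissible as above, for which $v$ is trapped from $s_0$. By separability, it is enough to prove the following: each $(\bu^*,X^*)\in\mathcal Z$ has a neighborhood $O$ such that the projection of $\mathcal Z\cap O$ on the data is nowhere dense.

We take for $O$ a product of two small closed balls. By continuous dependence, $\mathcal Z\cap O$ is closed. Its projection is closed too, because the second ball is compact. It remains to show that this projection has empty interior.

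\medskip
{\bf Step 2: Unstable variations of the data.} Consider the infinitesimal variations of the state $\vec v(s_0)$ of $(\bu^*,X^*)$ which satisfy
\[
\delta\omega=0,\qquad\delta\xi^-=0,\qquad\delta\vec q=\sum_ic_i(Y_i,Y_i)+\Big(0,\sum_{i,l}d_{il}Z_{il}\Big).
\]
Here $\delta\xi^+$ and $c$ are arbitrary, and the $d_{il}$ are determined by the linearization of \eqref{mod}. These variations form a subspace of $\cH$ of dimension $k+m$. On this subspace, $|d_{il}|\le o(1)|c|+Cs_0^{-\theta/2}|\delta\xi^+|$, and therefore
\[
\varrho\|\delta\vec q\|\le C\varrho|b(a,\delta\vec q)|+o(1)|\delta\xi^+| .
\]
So its non-zero elements violate \eqref{conecond} with $\delta g=0$, by a large factor. This remains true if we truncate them to a compact part of the hyperboloid lying in $\{t>t_1\}$, since the truncation error is exponentially small in $s_0$. Let $\vec\phi_1,\dots,\vec\phi_{k+m}$ be a basis of the truncated subspace.

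Solve the linearized equation $\partial_t^2\psi=\Delta\psi+f'(u^*)\psi$ backward, from the data $\vec\phi_j$ on the hyperboloid $s=s_0$ down to $t=0$. Let $\mathbf h_j\in H^1\times L^2$ be the resulting Cauchy data. The derivative of $\vec v(s_0)$ in the direction $\mathbf h_j$ is $\vec\phi_j$. By finite speed of propagation, the derivative of $g$ in this direction vanishes for $s>s_0$.

Now fix a small $\epsilon'>0$, and replace the $\mathbf h_j$ by close approximations in $C_c^\infty$. If $O$ is small, then throughout $O$, the derivative of $\vec v(s_0)$ along $\mathbf h_j$ is within $\epsilon'$ of $\vec\phi_j$, and the derivative of $g$ has norm $[\,\cdot\,]$ at most $\epsilon'$.

\medskip
{\bf Step 3: Counting dimensions.} Suppose that the projection of $\mathcal Z\cap O$ has an interior point. We may take this point $\bu$ in $C_c^\infty$. For every small $\lambda\in\R^{k+m}$, there is a vertex $X(\lambda)$ such that
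\[
\Big(\bu+\sum_j\lambda_j\mathbf h_j,\ X(\lambda)\Big)\in\mathcal Z\cap O .
\]
For these data, $F$ is bounded in $H^1$. By \eqref{gF}, $g$ and $\vec v(s_0)$ are then Lipschitz functions of the vertex. For two values of $\lambda$, we obtain
\[
\Big\|\delta\vec v(s_0)-\sum_j\delta\lambda_j\vec\phi_j\Big\|+[\delta g]\le C\epsilon'|\delta\lambda|+C(\bu)|\delta X| .
\]
If $\epsilon'$ and $O$ are small, Lemma \ref{lemcone} and Step 2 force $|\delta\lambda|\le C(\bu)|\delta X|$. A ball of $\R^{k+m}$ is then a Lipschitz image of a subset of $\R^{N+1}$. This is impossible, since $k+m>N+1$.
\end{proof}

\section{Balanced configurations and conclusion of the proofs}\label{sec5}

\begin{lem}[The index]\label{lemindex}\ \\
(i) A balanced configuration with $k\ge3$ has at least two solitons of each sign, and $m\ge1$.\\
(ii) The regular simplex with $k$ vertices, with $k_\pm\ge2$ signs of each kind, carries balanced weights. The resulting configuration is centred and non-degenerate, and $m=1$.\\
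(iii) The same holds for the square with alternating signs.
\end{lem}
\begin{proof}
(i) Recall that $P_{ij}<0$ when $\sigma_i=\sigma_j$ and $i\ne j$. Since the rows of $P$ add up to $1$,
\[
\sum_i\sigma_i=\sum_{i<j}P_{ij}(\sigma_i+\sigma_j),\qquad\sigma^T(\mathrm{Id}+P)\sigma=\sum_{i<j}P_{ij}(\sigma_i+\sigma_j)^2<0 .
\]
The inequality gives $m\ge1$. If at most one sign were negative, the two sides of the first identity would have opposite signs. The same is true if at most one sign were positive.

(ii) Let $c=|\omega_1-\omega_2|^{-2\beta}$. Give the weight $\mu_\pm$ to the solitons of sign $\pm$, where
\[
c\mu_+^2=\frac{k_--1}{k_+-1},\qquad c\mu_-^2=\frac{k_+-1}{k_--1}.
\]
Then $c\mu_+\mu_-=1$, and every row of $P$ adds up to $1$. On vectors of mean zero supported in one group, $\mathrm{Id}+P$ has the eigenvalue $1+c\mu_\pm^2>0$. On vectors which are constant on each group, it acts as
\[
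\begin{pmatrix}2-k_-&k_-\\k_+&2-k_+\end{pmatrix},
\]
with eigenvalues $2$ and $2-k<0$.

(iii) Take equal weights $\mu$ with $\mu^2(2^{1-\beta}-4^{-\beta})=1$, and let $e=4^{-\beta}\mu^2$. The eigenvalues of $\mathrm{Id}+P$ are $2$, $1+e$, $1+e$ and $-2e$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th2} and of Corollary \ref{cor3}]
Theorem \ref{th2} (i) follows from Propositions \ref{propdata} and \ref{propcone}. The lower bound on the measure holds because the set of pyramid points projects onto the ball $|x'''|\le1$. Theorem \ref{th2} (ii) was proved in Section \ref{sec4}.

Theorem \ref{th1} is the case of the simplex, for which $k+m=k+1$. Taking $x=x_0-r\omega_1$ in \eqref{cone}, we find $T(x)=T(x_0)-r+o(r)$, so that $x_0$ is characteristic.

By Lemma \ref{lemindex} (i), every balanced configuration with $k\ge3$ has $k\ge4$ and $k+m\ge k+1\ge5$. Items (i) and (ii) of Corollary \ref{cor3} then follow from Theorems \ref{th1} and \ref{th2} (ii). Item (iii) follows from item (i), Theorem \ref{th2} (i) and Lemma \ref{lemindex} (iii).
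\end{proof}

\appendix

\section{Details for the dynamics near $k$ solitons}\label{appA}

We prove Lemma \ref{lemdyn}, using the estimates of Appendix \ref{appB}. From \eqref{eqv} and \eqref{mod},
\begin{equation}\label{sys}
\dot q=\eta-\dot S,\qquad\dot\eta=-2\alpha\eta-Hq+f(S+q)-\sum_j\sigma_jQ_j^p+g,
\end{equation}
where $\dot S=\sum\sigma_i\dot a_{il}Z_{il}$.

\medskip
{\bf Part 1: Projections.} We differentiate the relation $n_{il}=0$ and use $HZ_{il}=pQ_i^{p-1}Z_{il}$. With $R_i$ as in Lemma \ref{lempt}, we get
\[
2\alpha(\dot S|Z_{il})-(\eta+2\alpha q|\dot Z_{il})=\sum_{j\ne i}\sigma_j\partial_{a_{il}}I(G_{ij})+(R_i+g|Z_{il}).
\]
The left-hand side equals $\sigma_i\dot a_{il}/c_1+(\mathcal M\dot a)_{il}$, where $1/c_1=2\alpha\|Z_{il}\|^2$. The matrix $\mathcal M$ is affine in $\vec q$, and by \eqref{QQ},
\[
|\mathcal M|+|\nabla_a\mathcal M|\le C(W|\log W|+\|\vec q\|).
\]
The first two derivatives of $I(G_{ij})$ with respect to $a$ are $O(W)$. Solving for $\dot a$ and using \eqref{estRi}, we obtain \eqref{eqa} and \eqref{estR}. In particular, $|\dot a|\le C(W+\|\vec q\|^2+\|g\|)$.

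Similarly, the identity $(H-pQ_i^{p-1})Y_i=-(1+2\alpha)Y_i$ gives
\[
\dot b_i-b_i=\sum_{j\ne i}\sigma_j(pQ_i^{p-1}Q_j|Y_i)+(R_i+g|Y_i)+O(|\dot a|).
\]
The sum is bounded by $C\sum_jI(G_{ij})\le CW$, and \eqref{eqb} follows.

\medskip
{\bf Part 2: A Lyapunov functional.} For a small $\tau>0$, we introduce the quadratic forms
\begin{equation}\label{AB2}
\begin{aligned}
\mathcal A(\vec q)&=\|\eta\|^2+(L_aq|q)+2\tau(q|\eta)+2\tau\alpha\|q\|^2,\\
\mathcal B(\vec q)&=(2\alpha-\tau)\|\eta\|^2+\tau(L_aq|q).
\end{aligned}
\end{equation}
For fixed $a$, we have $\dot{\mathcal A}=-2\mathcal B$ along the linear flow $\dot q=\eta$, $\dot\eta=-2\alpha\eta-L_aq$. By Lemma \ref{lemcoer},
\begin{equation}\label{coer2}
\min(\mathcal A,\mathcal B)(\vec q)\ge c\|\vec q\|^2-C(|b|^2+|n|^2).
\end{equation}
Let $\hat f(x)=|x|^{p+1}/(p+1)$, and set
\[
\mathcal F=\|\vec q\|^2-2\int_\HH\big(\hat f(S+q)-\hat f(S)-f(S)q\big)+2\tau(q|\eta)+2\tau\alpha\|q\|^2 .
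\]
This functional differs from $2E(\vec v)$ by terms of lower order, so \eqref{energy} allows us to differentiate it. Write $R_0=f(S)-\sum\sigma_jQ_j^p$. From \eqref{sys} and $n=0$, we find
\begin{align*}
\tfrac12\dot{\mathcal F}={}&-(2\alpha-\tau)\|\eta\|^2-\tau\big(Hq-f(S+q)+f(S)\,\big|\,q\big)\\
&+(R_0+g\,|\,\eta+\tau q)-(Hq-f'(S)q\,|\,\dot S).
\end{align*}
We have $\|f'(S)-\sum pQ_i^{p-1}\|_{L^\infty}\to0$ as $W\to0$. By Sobolev's inequality, $\mathcal F$ and the first line of the right-hand side therefore differ from $\mathcal A$ and $-\mathcal B$ by $o(\|\vec q\|^2)$, as $W+\|\vec q\|\to0$. By \eqref{AB}, \eqref{pt1} and the bound on $\dot a$, the second line is at most $C\|\vec q\|(W^{\theta_1/2}+\|\vec q\|^2+\|g\|)$. Hence
\[
c\|\vec q\|^2-C|b|^2\le\mathcal F\le C\|\vec q\|^2,\qquad\dot{\mathcal F}\le-c\mathcal F+C(|b|^2+W^{\theta_1}+\|g\|^2).
\]
This gives \eqref{eqq}. \qed

\section{Computation tool box}\label{appB}

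\begin{lem}[Interaction integrals]
Let $G=\la a,a'\ra\ge2$. Then $I(G)\le CG^{-\beta}$ and, for some $c_4>0$,
\begin{equation}\label{Iprime}
I'(G)=-c_4G^{-\beta-1}(1+O(G^{-1})),\qquad I''(G)=(\beta+1)c_4G^{-\beta-2}(1+O(G^{-1})).
\end{equation}
Moreover, for every $\gamma\ge1$,
\begin{equation}\label{QQ}
\int_\HH(Q_aQ_{a'})^\gamma\le CG^{-\beta\gamma}\log G .
\end{equation}
\end{lem}
\begin{proof}
We use Feynman's formula $x^{-\gamma_1}y^{-\gamma_2}=C\int_0^\infty\lambda^{\gamma_2-1}(x+\lambda y)^{-\gamma_1-\gamma_2}d\lambda$ and Lorentz invariance. For $\gamma_1,\gamma_2>0$ with $\gamma_1+\gamma_2>N-1$, we get
\[
\int_\HH\la a,z\ra^{-\gamma_1}\la a',z\ra^{-\gamma_2}dz=C\int_0^\infty\frac{\lambda^{\gamma_2-1}d\lambda}{(1+2G\lambda+\lambda^2)^{(\gamma_1+\gamma_2)/2}} .
\]
The function $I$ corresponds to $(\gamma_1,\gamma_2)=(\beta+2,\beta)$. Differentiating in $G$ and then replacing $\lambda$ by $\lambda/G$, we obtain the estimates on $I$. The choice $\gamma_1=\gamma_2=\beta$ gives \eqref{QQ} for $\gamma=1$. The general case follows because $\la a,z\ra\la a',z\ra\ge G/2$, by the triangle inequality.
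\end{proof}

\begin{lem}[Nonlinear terms]\label{lempt}
Let $W+\|q\|_{H^1}$ be small, and set
\begin{align*}
R_i&=f(S+q)-\sum_j\sigma_jQ_j^p-pQ_i^{p-1}(S+q-\sigma_iQ_i),\\
\mathcal N&=f(S+q)-\sum_j\sigma_jQ_j^p-\sum_jpQ_j^{p-1}q .
\end{align*}
Then
\begin{equation}\label{estRi}
\int_\HH Q_i\big(|R_i|+|\nabla_aR_i|\big)\le C(W^{\theta_1}+\|q\|_{H^1}^2),\qquad\|Q_i\partial_qR_i\|_{H^{-1}}\le C(W^{\theta_1/2}+\|q\|_{H^1}).
\end{equation}
Under \eqref{condp}, we also have
\begin{equation}\label{estN}
\|\mathcal N\|+\|\nabla_a\mathcal N\|\le C(W^{\theta_1/2}+\|q\|_{H^1}),\qquad\|\partial_q\mathcal N\|_{H^1\to L^2}\to0\ \mbox{ as }W+\|q\|_{H^1}\to0 .
\end{equation}
\end{lem}
\begin{proof}
At each point, let $A\ge B$ be the two largest numbers among the $Q_j$. Set $T_1=A^{p-1}B$ and $T_2=A^{p-1}B^2+AB^p$. Since $A$ is bounded, both $T_1^2$ and $T_2$ are at most $C(AB)^{\min(2,(p+1)/2)}$. As $\frac{p+1}2=1+\frac1\beta$, estimates \eqref{QQ} and \eqref{theta} give
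\begin{equation}\label{AB}
\int_\HH(T_1^2+T_2)\le CW^{\theta_1}.
\end{equation}
Expanding around the largest soliton, we get
\begin{equation}\label{pt1}
\Big|f(S)-\sum_j\sigma_jQ_j^p\Big|\le CT_1,\qquad Q_i|R_i|\le CT_2\ \mbox{ when }q=0 .
\end{equation}
For the second bound, note that $|R_i|\le C(A^{p-2}B^2+B^p)$ where $Q_i=A$. Elsewhere, $Q_i\le B$ and $|R_i|\le C(A^{p-1}B+AQ_i^{p-1})$.

Let $h=S+q-\sigma_iQ_i$. We have $Q_i|f'(\sigma_iQ_i+h)-f'(Q_i)|\le C\max(Q_i,|h|)^{p-1}\min(Q_i,|h|)$. Hence
\begin{equation}\label{pt2}
Q_i|\partial_qR_i|=Q_i|f'(S+q)-pQ_i^{p-1}|\le C(T_1+A^{p-1}|q|+|q|^p).
\end{equation}
Integrating in $q$, we find that $Q_i|R_i|\le CT_3$, where $T_3=T_2+T_1|q|+q^2+|q|^{p+1}$.

The derivatives with respect to $a$ obey the same bound. For $j\ne i$,
\[
Q_i|\nabla_{a_j}R_i|\le CQ_iQ_j\big|f'(S+q)-pQ_i^{p-1}-pQ_j^{p-1}\big| .
\]
This expression is symmetric in $i$ and $j$, so we may assume that $Q_j\le Q_i$, hence $Q_j\le B$. Then \eqref{pt2} bounds it by $CT_3$. For $j=i$,
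\[
Q_i|\nabla_{a_i}R_i|\le CQ_i^2\big|f'(\sigma_iQ_i+h)-f'(\sigma_iQ_i)-f''(\sigma_iQ_i)h\big| .
\]
This is at most $CQ_i^{p-1}h^2$ if $|h|\le Q_i/2$, and at most $C(Q_i^2|h|^{p-1}+Q_i^p|h|)$ otherwise. Both are bounded by $CT_3$. Now \eqref{estRi} follows from \eqref{AB} and Sobolev's inequality.

Finally, \eqref{pt1} and \eqref{pt2} give $|\mathcal N|+|\nabla_a\mathcal N|\le C(T_1+|q|+|q|^p)$. We also have
\[
|\partial_q\mathcal N|\le C\big((B+|q|)^{\min(p-1,1)}+|q|^{p-1}\big),\qquad B\le CW^{1/2}.
\]
Under \eqref{condp}, $H^1\subset L^{2p}$, and \eqref{estN} follows.
\end{proof}

\begin{lem}[Coercivity]\label{lemcoer}
If $W$ is small, then for all $\vec q=(q,\eta)\in\cH$,
\[
\|\eta\|^2+(L_aq|q)\ge c\|\vec q\|^2-C\big(|b(a,\vec q)|^2+|n(a,\vec q)|^2\big).
\]
\end{lem}
\begin{proof}
Consider first one soliton, centred at $(1,0)$. The operator is $L=H-(\beta+1)(\beta+2)z_0^{-2}$. For $q=z_0^{-\beta}w(y)$, with $y=z'/z_0$ in the unit ball, we compute
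\[
Hq=z_0^{-\beta-2}\big(-\Delta_y+(y\cdot\nabla+\beta)(y\cdot\nabla+\beta+1)\big)w,\qquad\int_\HH\frac{q^2}{z_0^2}=\int_{|y|<1}w^2(1-|y|^2)^\alpha dy .
\]
The operator acting on $w$ is symmetric for this weight and preserves the polynomials of each degree. The orthogonal polynomials of degree $j$ are therefore eigenfunctions, with eigenvalue $(\beta+j)(\beta+j+1)$, and they form a complete system (this is the spectral analysis of \cite{MZ16}). So $L$ has exactly one negative eigenvalue, and its kernel has dimension $N$ and is spanned by the $Z_l$. A direct computation gives $LY=-(1+2\alpha)Y$. The essential spectrum of $L$ is $[\alpha^2,\infty)$.

Write $\hat Y_i=Y_i/\|Y_i\|$. For every small $\epsilon'>0$, we deduce that
\begin{equation}\label{sharp}
(L_aq|q)\ge c\epsilon'\|q\|_{H^1}^2-C\epsilon'\sum_{i,l}(q|Z_{il})^2-(1+2\alpha+C\epsilon')\sum_i(q|\hat Y_i)^2
\end{equation}
when $k=1$. For $k$ solitons, we use a partition of unity $\chi_0^2+\sum_i\chi_i^2=1$. Here $\chi_i$ is supported near $a_i$ and equals $1$ on a ball of radius $c|\log W|$, and all gradients are $O(1/|\log W|)$. We apply \eqref{sharp} to each $\chi_iq$, and the coercivity of $H$ to $\chi_0q$. All errors are $o(\|q\|_{H^1}^2)$ as $W\to0$. Thus \eqref{sharp} holds for $k$ solitons when $W$ is small in terms of $\epsilon'$.

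By definition,
\[
2\alpha(q|Z_{il})=n_{il}-(\eta|Z_{il}),\qquad(1+2\alpha)(q|Y_i)=b_i-(\eta|Y_i).
\]
Moreover, $\sum_i(\eta|\hat Y_i)^2\le(1+o(1))\|\eta\|^2$. Therefore
\[
\|\eta\|^2+(L_aq|q)\ge c\epsilon'\|q\|_{H^1}^2+\Big(1-\frac1{1+2\alpha}-C\epsilon'\Big)\|\eta\|^2-C(\epsilon')(|b|^2+|n|^2).
\]
Since $\alpha>0$, the lemma follows by fixing $\epsilon'$ small.
\end{proof}

\end{document}
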